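\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{The number-on-forehead complexity of greater-than}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the randomized communication complexity of deciding whether $x_1+\dots+x_{k-1}>x_k$, where each of $k$ players carries one of these $n$-bit integers on the forehead. It is $\Theta(\log n)$ for every fixed $k$. The lower bound, $2^{2-k}\log n-8$, holds even when the players share unlimited entanglement. We also show that $(1-o(1))\log\log n$ bits remain necessary for exponentially many players, and we prove an XOR lemma. These results follow from a power saving for an operator-valued, multi-parameter simplex Hilbert transform, with constants independent of its degree.
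\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The greater-than function of $k\geq 2$ integers $x_1,\dots,x_k\in\{0,\dots,2^n-1\}$ is
\begin{equation}\label{eq:GT}
\GT_{k,n}(x_1,\dots,x_k):=
\begin{cases}
+1 & \text{if } x_1+\dots+x_{k-1}>x_k,\\
-1 & \text{otherwise.}
\end{cases}
\end{equation}
In the number-on-forehead model of Chandra, Furst, and Lipton \cite{CFL}, player $j$ sees every input except $x_j$, and the players communicate by writing bits on a common blackboard. Comparing a sum with a threshold is a basic task in this model: it is the step by which protocols evaluate threshold gates \cite{Nisan,Viola}.

Let $\CC(f)$ be the least number of bits that a public-coin protocol must write in order to compute $f$ with probability at least $2/3$ on every input. Let $\CC^*(f)$ be the same quantity when the players may also share an arbitrary entangled state (Definition \ref{def:protocol}). Our subject is the size of these quantities for $f=\GT_{k,n}$.

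For two players the answer is known. A protocol in \cite{Nisan} compares two $n$-bit integers with error $\delta$ using $O(\log(n/\delta))$ bits. Viola \cite{Viola} proved the matching lower bound $\Omega(\log n)$, improving on Smirnov's bound $\Omega(\sqrt{\log n})$. Other proofs are due to Braverman and Weinstein \cite{BW} and to Ramamoorthy and Sinha \cite{RS}, and Srinivasan and Yehudayoff \cite{SY} determined the discrepancy. For two players, discrepancy bounds extend to entangled protocols by the work of Linial and Shraibman \cite{LS}.

The upper bound passes to more players, since player $k$ knows the left side of the inequality in \eqref{eq:GT} and player $1$ knows the right side. The lower bounds do not, because the remaining players see parts of both sides. Deterministic lower bounds follow from those for testing $x_1+\dots+x_{k-1}=x_k$ in \cite{CFL}, but that test has constant randomized complexity. We are not aware of any previously stated lower bound for $\CC(\GT_{k,n})$ that tends to infinity with $n$, for any $k\geq3$. Our main result closes this gap for every fixed $k$.

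\begin{theorem}\label{thm:main}
Let $2\leq k\leq 2^{n/2}$. Then
\begin{equation}\label{eq:main-1}
2^{2-k}\log n-8\leq \CC^*(\GT_{k,n})\leq \CC(\GT_{k,n})\leq C\log n
\end{equation}
with an absolute constant $C$. In the same range of $k$,
\begin{equation}\label{eq:main-2}
\CC^*(\GT_{k,n})\geq \log\log n-\log(8+\log\log n).
\end{equation}
\end{theorem}

By teleportation, a protocol that exchanges $q$ qubits along a prescribed schedule and then announces its answer can be run with entanglement and $2q+1$ bits. Hence, for fixed $k$, the quantum communication complexity of $\GT_{k,n}$ is also $\Theta(\log n)$, whatever state the players share in addition to public randomness. We do not determine the dependence on $k$. When $k$ exceeds $\log\log n$, a gap between $\log\log n$ and $\log n$ remains.

Entanglement is a real issue for $k\geq3$. Classical discrepancy controls quantum protocols without entanglement \cite{LSS}, or with entanglement of a special form \cite{BBLV}. General tripartite states, however, can increase the bias of a game by an unbounded factor \cite{PWPVJ}. For this reason we estimate operator-valued forms directly.

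\subsection{Small advantage, XOR lemma, and curved thresholds}

Let $\GT_{k,n}^{\oplus m}$ be the product of the values of $m$ independent instances of \eqref{eq:GT}, where player $j$ carries the $j$th input of each instance. We deduce Theorem \ref{thm:main} from the case $m=1$ of the following estimate.

\begin{theorem}\label{thm:xor}
Let $2\leq k\leq 2^{n/2}$ and $m,c\geq1$. Suppose that an entangled protocol of cost at most $c$ computes $\GT_{k,n}^{\oplus m}$ with probability at least $(1+\varepsilon)/2$ on every input. Then
\begin{equation}\label{eq:xor}
\varepsilon\leq 2^c\big(64\,n^{-2^{2-r}}\big)^m,\qquad r:=\min(k,c+1).
\end{equation}
\end{theorem}

For fixed $k$ and large $n$, a protocol thus needs $\Omega(m\log n)$ bits even to reach advantage $n^{-2^{1-k}m}$. When $m\leq n$ this is optimal up to a constant, as one sees by solving each instance with error $1/(3m)$.

The lower bound also applies to nonlinear comparisons, such as deciding whether $x_1x_2>x_3$ for $n$-bit fractions.

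\begin{corollary}\label{cor:curved}
Let $k\geq2$ and let $P\colon[0,1]^k\to\R$ be of class $C^2$. Suppose that $P(a)=0$ at a point $a\in(0,1)^k$ where no first partial derivative of $P$ vanishes. Then deciding whether $P(2^{-n}x)>0$, for $x\in\{0,\dots,2^n-1\}^k$, requires at least $2^{2-k}\log n-C_P$ bits, even with entanglement.
\end{corollary}

\subsection{The Hilbert kernel and simplex forms}

Under the uniform distribution, a few leading bits usually decide \eqref{eq:GT}. A hard distribution should instead spread the difference $t=x_1+\dots+x_{k-1}-x_k$ over all scales. We give it the weight $|K_R(t)|$, where $R\geq1$ is an integer and
\begin{equation}\label{eq:kernel}
K_R(t):=\frac{\one_{I_R}(t)}{t-\frac12},\qquad I_R:=\{-R+1,\dots,R\},\qquad L_R:=\sum_{t\in\Z}|K_R(t)|.
\end{equation}
On $I_R$, the sign of $K_R(t)$ is the value of $\GT_{k,n}$. The mass $L_R$ is comparable to $\log(2R)$.

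The correlation of a transcript with this kernel is a form of the following type. Let $G=\Z^m$, and let $\mathcal M_1,\dots,\mathcal M_k$ be $*$-algebras of bounded operators on a Hilbert space, such that elements of different algebras commute. We call a tuple of functions $A_j\colon G^k\to\mathcal M_j$ \emph{admissible} if each $A_j$ is independent of $x_j$ and finitely supported in the other $k-1$ variables. We write $\|A_j\|_p$ for the $\ell^p(G^{k-1})$ norm, in those variables, of the operator norm of $A_j$. A \emph{kernel} is a finitely supported function $K\colon G\to\R$. Its simplex form is the operator
\begin{equation}\label{eq:form}
\Lambda_K(A_1,\dots,A_k):=\sum_{x\in G^k}K(x_1+\dots+x_k)\,A_1(x)\cdots A_k(x).
\end{equation}
We use the exponents
\begin{equation}\label{eq:exponents}
p_{k,1}:=2^{k-1},\qquad p_{k,j}:=2^{k-j+1}\quad(2\leq j\leq k),
\end{equation}
whose reciprocals add up to $1$.

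\begin{theorem}\label{thm:simplex}
For all $k\geq2$, all $m,R\geq1$, and every admissible tuple on $G=\Z^m$,
\begin{equation}\label{eq:simplex}
\big\|\Lambda_{K_R^{\otimes m}}(A_1,\dots,A_k)\big\|
\leq\big(12\,L_R^{1-2^{2-k}}\big)^m\prod_{j=1}^k\|A_j\|_{p_{k,j}}.
\end{equation}
\end{theorem}

H\"older's inequality alone gives the constant $L_R^m$. For scalar functions and $m=1$, the form in \eqref{eq:simplex} is a discrete truncated simplex Hilbert transform. Zorin-Kranich \cite{ZK}, extending work of Tao \cite{Tao}, first improved on the trivial bound for the continuous transform. Durcik, Kova\v{c}, and Thiele \cite{DKT} then obtained a power saving, with the same power and the same Lebesgue exponents as in \eqref{eq:simplex}, and with a constant depending on $k$. Recently, the scalar transform with $k=3$ was shown to be bounded \cite{OpenAI,THT}.

The scalar one-parameter case of Theorem \ref{thm:simplex}, for fixed $k$, is therefore essentially the theorem of \cite{DKT}. Together with our reduction in Section \ref{sec:lower}, that case already yields the order $\log n$ for classical protocols. The new features of Theorem \ref{thm:simplex} are the noncommuting values, the absolute constant, and the arbitrary number of parameters. We need them for entanglement, for \eqref{eq:main-2}, and for the XOR lemma, respectively. The proof does not use any of the results just cited.

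\subsection{Outline of the argument}

We remove the players one at a time by the Cauchy--Schwarz inequality. This device goes back to Babai, Nisan, and Szegedy \cite{BNS}. It was applied to entangled strategies for free games and line games by Bannink, Bri\"et, Buhrman, Labib, and Lee \cite{BBBLL}, and an induction on the degree of the simplex also underlies \cite{ZK}. Each step replaces a kernel $K$ by the products
\begin{equation}\label{eq:derivative}
\partial_hK(t):=K(t)K(t+h),\qquad h\in G.
\end{equation}
Since our kernel is singular, we allow it to be decomposed between consecutive steps. The cost of the best such procedure is a seminorm $N_k$, defined in Section \ref{sec:norms}. It has the following two properties.

\begin{proposition}\label{prop:domination}
For every $k\geq2$, every kernel $K$, and every admissible tuple,
\[
\|\Lambda_K(A_1,\dots,A_k)\|\leq N_k(K)\prod_{j=1}^k\|A_j\|_{p_{k,j}}.
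\]
\end{proposition}

\begin{proposition}\label{prop:kernel}
For all $k\geq2$ and $R\geq1$ we have $N_k(K_R)\leq12\,L_R^{1-2^{2-k}}$.
\end{proposition}

The second proposition rests on partial fractions, as do Cotlar's identity \cite{Cotlar} and the proof of Hilbert's inequality in \cite{MV}. Up to a boundary term, $\partial_hK_R$ is the difference of two translates of $K_R$, divided by $h$. The same kernel thus reappears, with one player fewer.

The seminorm $N_k$ is submultiplicative under tensor products (Lemma \ref{lem:norms}), so the two propositions imply Theorem \ref{thm:simplex}. We obtain Theorem \ref{thm:xor} by applying \eqref{eq:simplex} to each transcript. Only the players who speak in that transcript need to be counted; this observation is also used by Podolskii and Sherstov \cite{PS}. Granting Theorem \ref{thm:xor}, we can already conclude.

\begin{proof}[Proof of Theorem \ref{thm:main}]
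Player $k$ knows $x_1+\dots+x_{k-1}$, which has at most $2n$ bits, and player $1$ knows $x_k$. The two-party protocol of \cite{Nisan} gives the last inequality in \eqref{eq:main-1}. The middle inequality holds by definition.

Let $c=\CC^*(\GT_{k,n})$. The function is not constant, so $c\geq1$. Theorem \ref{thm:xor} with $m=1$ and $\varepsilon=1/3$ gives
\[
c\geq 2^{2-r}\log n-\log192\geq\max(2^{2-k},2^{1-c})\log n-8.
\]
This proves \eqref{eq:main-1}, and it shows that $2^c(c+8)\geq\log n$. Put $\lambda=\log\log n$. If $c>\lambda$, then \eqref{eq:main-2} is clear. Otherwise $2^c\geq2^\lambda/(\lambda+8)$, which is \eqref{eq:main-2}.
\end{proof}

\subsection{Structure of the paper}

Section \ref{sec:protocols} defines entangled protocols and writes their transcript probabilities as products of commuting operators. Section \ref{sec:norms} introduces $N_k$ and proves Proposition \ref{prop:domination}. Section \ref{sec:kernel} proves Proposition \ref{prop:kernel} and Theorem \ref{thm:simplex}. Section \ref{sec:lower} constructs the hard distribution and proves Theorem \ref{thm:xor} and Corollary \ref{cor:curved}.

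\subsection{Notation}

The logarithm to base $2$ is $\log$, and the natural logarithm is $\ln$. For kernels $K,K'$ we set $(K\otimes K')(t,t')=K(t)K'(t')$. The Fourier transform of a kernel on $\Z^m$ is
\[
\widehat K(\theta)=\sum_{t\in\Z^m}K(t)e^{-it\cdot\theta},\qquad\theta\in\R^m.
\]
A norm without a subscript is a Hilbert space norm or an operator norm. Inner products are linear in the first entry.

\section{Operator representation of protocols}\label{sec:protocols}

\begin{definition}[Entangled protocol]\label{def:protocol}
A protocol without public coins consists of Hilbert spaces $\mathcal H_1,\dots,\mathcal H_k$, a unit vector $\psi\in\mathcal H_1\otimes\dots\otimes\mathcal H_k$ independent of the input, and a finite rooted binary tree.

Each internal node $v$ has a speaker $j(v)$. It also has two operators $M_{v,0}(x)$ and $M_{v,1}(x)$ on $\mathcal H_{j(v)}$, which do not depend on $x_{j(v)}$ and satisfy
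\[
M_{v,0}(x)^*M_{v,0}(x)+M_{v,1}(x)^*M_{v,1}(x)=1.
\]
At $v$, the speaker performs this measurement and writes the outcome, which selects a child of $v$. A leaf $\tau$, reached through nodes $v_1,\dots,v_l$ with outcomes $b_1,\dots,b_l$, has probability
\[
\Pr(\tau\mid x)=\|M_{v_l,b_l}(x)\cdots M_{v_1,b_1}(x)\psi\|^2,
\]
where each operator acts on its own tensor factor. Each leaf carries an output $\out(\tau)\in\{-1,1\}$.

An \emph{entangled protocol of cost at most $c$} is a probability distribution, independent of the input, over such protocols with trees of depth at most $c$.
\end{definition}

Mixed states and general local operations are covered by enlarging the spaces $\mathcal H_j$. Classical public-coin protocols are the case where $\mathcal H_j=\mathbb C$ and $M_{v,b}(x)\in\{0,1\}$. We denote by $\mathcal M_j$ the algebra of bounded operators acting on the $j$th tensor factor only.

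\begin{lemma}\label{lem:representation}
For every leaf $\tau$ of a protocol without public coins, there are operators $E_j^\tau(x)\in\mathcal M_j$ of norm at most $1$ such that
\[
\Pr(\tau\mid x)=\langle E_1^\tau(x)\cdots E_k^\tau(x)\psi,\psi\rangle.
\]
The operator $E_j^\tau(x)$ is independent of $x_j$. It is the identity if player $j$ does not speak on the path to $\tau$.
\end{lemma}

\begin{proof}
Let $M_j^\tau(x)$ be the product, in their original order, of the operators $M_{v_i,b_i}(x)$ with $j(v_i)=j$. It is a contraction independent of $x_j$. Operators of different players commute, so $\Pr(\tau\mid x)=\|M_1^\tau(x)\cdots M_k^\tau(x)\psi\|^2$. Take $E_j^\tau=(M_j^\tau)^*M_j^\tau$.
\end{proof}

\section{Seminorms on kernels and domination of simplex forms}\label{sec:norms}

\subsection{The seminorms}

The recursion below resembles that of the Gowers norms \cite{Gowers}. It differs in summing first powers over $h$ and in permitting a decomposition at every stage.

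\begin{definition}\label{def:norms}
For a kernel $K$ on $G=\Z^m$, let $N_2(K):=\sup_\theta|\widehat K(\theta)|$. For $k\geq3$, define recursively
\[
\nu_k(K):=\Big(\sum_{h\in G}N_{k-1}(\partial_hK)\Big)^{1/2},
\qquad
N_k(K):=\inf\sum_i\nu_k(K_i).
\]
The infimum runs over all decompositions of $K$ into a finite sum $\sum_iK_i$ of kernels.
\end{definition}

\begin{lemma}\label{lem:norms}
For every $k\geq2$, the functional $N_k$ is a translation invariant seminorm. For all kernels $K$ on $\Z^m$ and $K'$ on $\Z^{m'}$,
\[
N_k(K)\leq\|K\|_1,\qquad N_k(K\otimes K')\leq N_k(K)N_k(K').
\]
\end{lemma}

\begin{proof}
For $k=2$ these are elementary properties of the Fourier transform. Let $k\geq3$ and assume the lemma for $k-1$.

The map $\partial_h$ commutes with translations and satisfies $\partial_h(\lambda K)=\lambda^2\partial_hK$. Hence $\nu_k$ is translation invariant and absolutely homogeneous. The infimum defining $N_k$ preserves both properties and is subadditive. Next,
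\[
N_k(K)^2\leq\nu_k(K)^2\leq\sum_h\|\partial_hK\|_1=\|K\|_1^2.
\]
Finally, $\partial_{(h,h')}(K\otimes K')=\partial_hK\otimes\partial_{h'}K'$, and so $\nu_k(K\otimes K')\leq\nu_k(K)\nu_k(K')$. If $K=\sum_iK_i$ and $K'=\sum_lK'_l$, it follows that
\[
N_k(K\otimes K')\leq\sum_{i,l}\nu_k(K_i\otimes K_l')
\leq\Big(\sum_i\nu_k(K_i)\Big)\Big(\sum_l\nu_k(K'_l)\Big).
\]
Taking infima completes the induction.
\end{proof}

\subsection{Removing one player}

\begin{proof}[Proof of Proposition \ref{prop:domination}]
We use induction on $k$. Fix unit vectors $\psi,\psi'$.

For $k=2$, put $u(x_1)=A_2(x_1)\psi$ and $v(x_2)=A_1(x_2)^*\psi'$. Then
\[
\langle\Lambda_K(A_1,A_2)\psi,\psi'\rangle
=\sum_{x_2}\Big\langle\sum_{x_1}K(x_1+x_2)u(x_1),v(x_2)\Big\rangle.
\]
The inner sum is the convolution of $K$ with $u(-\,\cdot)$. By Plancherel's theorem for functions with values in a Hilbert space, the whole expression has absolute value at most $N_2(K)\|A_1\|_2\|A_2\|_2$.

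Now let $k\geq3$. The form is linear in $K$, so it suffices to prove the estimate with $\nu_k(K)$ in place of $N_k(K)$. Write $x=(y,w)$ with $y\in G^{k-1}$ and $w\in G$, and set
\[
s(y):=y_1+\dots+y_{k-1},\qquad F(y,w):=A_1(y,w)\cdots A_{k-1}(y,w).
\]
The supports of $A_1$ and $A_2$ together restrict every variable. Thus $F$ is finitely supported, and the sums below are finite. Since $A_k$ depends only on $y$ and commutes with $F$,
\[
\langle\Lambda_K(A_1,\dots,A_k)\psi,\psi'\rangle
=\sum_y\Big\langle\sum_wK(s(y)+w)F(y,w)\psi,\;A_k(y)^*\psi'\Big\rangle.
\]
By the Cauchy--Schwarz inequality, the square of its absolute value is at most $\|A_k\|_2^2\,\Sigma$, where
\begin{equation}\label{eq:square}
\begin{aligned}
\Sigma&:=\sum_y\Big\|\sum_wK(s(y)+w)F(y,w)\psi\Big\|^2\\
&\phantom{:}=\sum_{h,w}\sum_y\partial_hK(s(y)+w)\,\langle F(y,w+h)^*F(y,w)\psi,\psi\rangle.
\end{aligned}
\end{equation}

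Elements of different algebras commute, and therefore
\[
F(y,w+h)^*F(y,w)=\prod_{j=1}^{k-1}B_j^{w,h}(y),
\qquad B_j^{w,h}(y):=A_j(y,w+h)^*A_j(y,w).
\]
No two elements of the same algebra have been exchanged here. The function $B_j^{w,h}$ takes values in $\mathcal M_j$ and is independent of $y_j$, so these functions form an admissible tuple of length $k-1$.

For $j<k$, let $a_j(w)$ be the $\ell^{p_{k,j}}$ norm of $\|A_j(y,w)\|$ in the variables $y_i$, $i\neq j$. Since $p_{k,j}=2p_{k-1,j}$, H\"older's inequality gives
\[
\|B_j^{w,h}\|_{p_{k-1,j}}\leq a_j(w+h)a_j(w).
\]
For fixed $h$ and $w$, the sum over $y$ in \eqref{eq:square} is a matrix coefficient of a simplex form whose kernel is a translate of $\partial_hK$. The induction hypothesis and translation invariance yield
\[
\Sigma\leq\sum_hN_{k-1}(\partial_hK)\sum_w\prod_{j=1}^{k-1}a_j(w+h)a_j(w).
\]
We have $\sum_{j<k}2/p_{k,j}=1$. Applying H\"older's inequality in $w$ to the $2(k-1)$ factors, we obtain
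\[
\Sigma\leq\nu_k(K)^2\prod_{j=1}^{k-1}\|A_j\|_{p_{k,j}}^2.
\]
As $p_{k,k}=2$, this is the required estimate.
\end{proof}

\section{Bounds for the Hilbert kernel}\label{sec:kernel}

Throughout this section we fix $R$ and abbreviate $K=K_R$, $I=I_R$, and $L=L_R$. We first record the size of $L$:
\begin{equation}\label{eq:L}
L=4\sum_{j=1}^R\frac1{2j-1}\geq2\sum_{h=1}^{2R}\frac1h\geq2\ln(2R+2).
\end{equation}
The last inequality holds because $\sum_{h\leq l}1/h-\ln(l+2)$ is positive at $l=2$ and increases with $l$. The next lemma is a classical estimate for the partial sums of the square wave.

\begin{lemma}\label{lem:base}
We have $N_2(K)\leq12$.
\end{lemma}

\begin{proof}
Pairing $t=j$ with $t=1-j$ shows that $|\widehat K(2\varphi)|=4|g(\varphi)|$, where
\[
g(\varphi):=\sum_{j=1}^R\frac{\sin((2j-1)\varphi)}{2j-1}.
\]
The function $|g|$ is even, has period $\pi$, and vanishes at $0$. We may therefore assume $0<\varphi\leq\pi/2$. Let $l=\lfloor1/\varphi\rfloor$. The terms with $j\leq l$ contribute at most $l\varphi\leq1$. For every $q\geq0$,
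\[
\sum_{j=1}^q\sin((2j-1)\varphi)=\frac{\sin^2(q\varphi)}{\sin\varphi}\in\Big[0,\frac1{\sin\varphi}\Big].
\]
Summation by parts bounds the contribution of the terms with $j>l$ by
\[
\frac1{(2l+1)\sin\varphi}\leq\frac{\varphi}{\sin\varphi}\leq\frac\pi2.
\]
Hence $|g|\leq3$.
\end{proof}

\begin{lemma}\label{lem:recursion}
For $k\geq3$ we have $N_k(K)^2\leq L\,(2N_{k-1}(K)+14)$.
\end{lemma}

\begin{proof}
We bound $\nu_k(K)^2=\sum_hN_{k-1}(\partial_hK)$. The terms with $|h|\geq2R$ vanish. Since $|K|\leq2$, the term $h=0$ is at most $\|K^2\|_1\leq2L$.

For $0<|h|<2R$, the identity
\[
\frac1{(t-\frac12)(t+h-\frac12)}=\frac1h\Big(\frac1{t-\frac12}-\frac1{t+h-\frac12}\Big)
\]
gives
\begin{equation}\label{eq:partial-fractions}
\partial_hK(t)=\frac{K(t)-K(t+h)}h-e_h(t),
\end{equation}
with the boundary term
\[
e_h(t):=\frac{K(t)\one_{\Z\setminus I}(t+h)-K(t+h)\one_{\Z\setminus I}(t)}h.
\]
By Lemma \ref{lem:norms},
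\[
N_{k-1}(\partial_hK)\leq\frac2{|h|}N_{k-1}(K)+\|e_h\|_1.
\]
According to \eqref{eq:L}, we have $\sum_{0<|h|<2R}1/|h|\leq L$. The first terms on the right thus add up to at most $2LN_{k-1}(K)$.

It remains to sum the boundary terms. If $t\in I$ and $t+h\notin I$, then $|t-\frac12|+|h|\geq|t+h-\frac12|>R$. Consequently
\[
\frac{|K(t)|}{|h|}=\frac{|K(t)|+|h|^{-1}}{|t-\frac12|+|h|}\leq\frac{|K(t)|+|h|^{-1}}R.
\]
The substitution $(t,h)\mapsto(t+h,-h)$ exchanges the two parts of $e_h(t)$. There are $2R$ values of $t\in I$ and fewer than $4R$ values of $h$, so
\[
\sum_{0<|h|<2R}\|e_h\|_1
\leq\frac2R\sum_{0<|h|<2R}\sum_{t\in I}\big(|K(t)|+|h|^{-1}\big)
\leq\frac2R(4RL+2RL)=12L.
\]
Adding the three contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
The case $k=2$ is Lemma \ref{lem:base}. Let $k\geq3$ and assume the bound for $k-1$. Since $L\geq1$ and $1-2^{3-k}\geq0$, Lemma \ref{lem:recursion} gives
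\[
N_k(K)^2\leq L\big(24L^{1-2^{3-k}}+14\big)\leq38L^{2-2^{3-k}}\leq\big(12L^{1-2^{2-k}}\big)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simplex}]
By Lemma \ref{lem:norms} and Proposition \ref{prop:kernel},
\[
N_k(K^{\otimes m})\leq N_k(K)^m\leq\big(12L^{1-2^{2-k}}\big)^m.
\]
Now apply Proposition \ref{prop:domination}.
\end{proof}

\section{Communication lower bounds}\label{sec:lower}

\subsection{The hard distribution}

Let $2\leq k\leq2^{n/2}$ and $m\geq1$. We choose
\[
R:=\Big\lfloor\frac{2^{n-1}}k\Big\rfloor,\qquad L:=L_R,\qquad Q:=\{R,\dots,2R-1\}^m.
\]
The assumption on $k$ forces $n\geq2$, and hence $R\geq1$. Moreover $2R+2>2^n/k\geq2^{n/2}$, so \eqref{eq:L} gives
\begin{equation}\label{eq:L-n}
L\geq n\ln2\geq n/2.
\end{equation}

Draw $x_1,\dots,x_{k-1}$ independently and uniformly from $Q$. Independently of these, draw $t\in\Z^m$ with probability $|K_R^{\otimes m}(t)|/L^m$, and put
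\[
x_k:=x_1+\dots+x_{k-1}-t.
\]
Every coordinate of $x_k$ is at least $(k-2)R\geq0$ and less than $2kR\leq2^n$. Thus $x=(x_1,\dots,x_k)$ is a valid input for $f:=\GT_{k,n}^{\oplus m}$. Let $\mu$ be its distribution. On the support of $\mu$, the value $f(x)$ is the sign of $K_R^{\otimes m}(t)$. Therefore
\begin{equation}\label{eq:signed-measure}
f(x)\mu(x)=\frac{K_R^{\otimes m}(x_1+\dots+x_{k-1}-x_k)}{L^mR^{m(k-1)}}\prod_{j=1}^{k-1}\one_Q(x_j).
\end{equation}

\subsection{The single transcript estimate}

\begin{lemma}\label{lem:transcript}
Consider a protocol without public coins, of depth at most $c$, where $c\geq1$. With $r=\min(k,c+1)$, each of its leaves $\tau$ satisfies
\[
\Big|\sum_xf(x)\mu(x)\Pr(\tau\mid x)\Big|\leq\big(64\,n^{-2^{2-r}}\big)^m.
\]
\end{lemma}

\begin{proof}
Let $J$ consist of player $k$ and the players who speak on the path to $\tau$. If this gives $J=\{k\}$, add player $1$. The cardinality $d$ of $J$ then satisfies $2\leq d\leq r$.

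Take the operators $E_j^\tau$ from Lemma \ref{lem:representation}. Those with $j\notin J$ are the identity. We extend the others by zero whenever an input visible to player $j$ is out of range.

Fix $x_j\in Q$ for all $j\notin J$, and introduce the variables
\[
y_j:=x_j\quad(j\in J\setminus\{k\}),\qquad y_k:=\sum_{j\notin J}x_j-x_k.
\]
The argument of the kernel in \eqref{eq:signed-measure} becomes $\sum_{j\in J}y_j$. For $j\in J$, the operator $E_j^\tau$ is a function of $y=(y_i)_{i\in J}$ that does not depend on $y_j$. With $Q':=\{-3R+1,\dots,0\}^m$, define
\begin{align*}
A_k(y)&:=E_k^\tau\prod_{i\in J\setminus\{k\}}\one_Q(y_i),\\
A_j(y)&:=E_j^\tau\,\one_{Q'}\Big(\sum_{i\in J\setminus\{j\}}y_i\Big)\prod_{i\in J\setminus\{j,k\}}\one_Q(y_i)
\qquad(j\in J\setminus\{k\}).
\end{align*}

These functions form an admissible tuple of contractions. The support of $A_k$ has at most $R^{m(d-1)}$ points, and that of every other $A_j$ has at most $3^mR^{m(d-1)}$ points. We list $J$ in increasing order, so that $A_k$ receives the exponent $p_{d,d}=2$. The reciprocals of the other exponents add up to $1/2$. Hence the product of norms in \eqref{eq:simplex} is at most $3^{m/2}R^{m(d-1)}$.

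The cutoffs to $Q'$ do not change the form. Indeed, if $\sum_{i\in J}y_i\in I_R^m$ and $y_j\in Q$, then $\sum_{i\in J\setminus\{j\}}y_i\in I_R^m-Q\subset Q'$. By Lemma \ref{lem:representation} and \eqref{eq:signed-measure}, it follows that
\[
\sum_{(x_j)_{j\in J}}f(x)\mu(x)\Pr(\tau\mid x)
=\frac{\big\langle\Lambda_{K_R^{\otimes m}}\big((A_j)_{j\in J}\big)\psi,\psi\big\rangle}{L^mR^{m(k-1)}}.
\]
We apply Theorem \ref{thm:simplex} with $d$ functions, and then sum over the $R^{m(k-d)}$ choices of $(x_j)_{j\notin J}$. The powers of $R$ cancel, and we are left with
\[
\Big|\sum_xf(x)\mu(x)\Pr(\tau\mid x)\Big|\leq\big(12\sqrt3\,L^{-2^{2-d}}\big)^m.
\]
By \eqref{eq:L-n} and $2\leq d\leq r$, we have $L^{-2^{2-d}}\leq2n^{-2^{2-d}}\leq2n^{-2^{2-r}}$. Since $24\sqrt3<64$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:xor}]
When $x$ is drawn from $\mu$, the expected product of $f(x)$ and the output of the protocol is at least $\varepsilon$. Conditionally on the public coins, this expectation equals
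\[
\sum_\tau\out(\tau)\sum_xf(x)\mu(x)\Pr(\tau\mid x).
\]
There are at most $2^c$ leaves, so Lemma \ref{lem:transcript} bounds this expression by the right side of \eqref{eq:xor}. Averaging over the coins finishes the proof.
\end{proof}

\subsection{Curved thresholds}

\begin{proof}[Proof of Corollary \ref{cor:curved}]
We may assume that $n$ is large in terms of $P$, since smaller values are absorbed into $C_P$. Let $l=\lfloor n/4\rfloor$, so that $k\leq2^{l/2}$. Given an input $u$ for $\GT_{k,l}$, put
\[
v:=\big(u_1,\dots,u_{k-1},-u_k-\tfrac12\big).
\]
The sum $v_1+\dots+v_k$ has absolute value at least $1/2$, and its sign is $\GT_{k,l}(u)$. Define
\[
x_j:=\Big\lfloor2^n\Big(a_j+\frac{2^{-3l}v_j}{\partial P/\partial x_j(a)}\Big)\Big\rfloor.
\]
The point $2^{-n}x$ lies within $O(2^{-2l})$ of $a$, so $x$ is a valid input for large $n$. Taylor's formula and the inequality $2^{-n}\leq2^{-4l}$ give
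\[
P(2^{-n}x)=2^{-3l}(v_1+\dots+v_k)+O(2^{-4l}),
\]
where the implicit constants depend only on $P$ and $a$. For large $n$, the sign of $P(2^{-n}x)$ is therefore $\GT_{k,l}(u)$.

Each $x_j$ is a function of $u_j$ alone, so every player can compute the new visible inputs without communication. A protocol for the predicate $P(2^{-n}x)>0$ thus gives a protocol of the same cost for $\GT_{k,l}$. By Theorem \ref{thm:main}, that cost is at least $2^{2-k}\log l-8\geq2^{2-k}\log n-11$.
\end{proof}

\end{document}
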